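\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
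\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Fl}{\mathscr{F}\!\ell}
\newcommand{\Qbar}{\overline{\IQ}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title{Flach systems for Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Shimura variety of Hodge type, we study the Hecke action on the derived cohomology of the frame bundle of the Hodge line bundle. We show that the nilpotent part of this action is a geometric Euler system for the adjoint of the middle cohomology. This extends Flach's construction from modular curves to arbitrary dimension. We compute the ramification of the classes by a first order refinement of the Eichler--Shimura congruence relations. We deduce cases of the Bloch--Kato conjecture for adjoint representations, including the geometric origin of extension classes in their Tate twists.
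\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Eichler--Shimura relations express the eigenvalues of Frobenius on the cohomology of a Shimura variety through Hecke eigenvalues. For Shimura varieties of Hodge type they were proved by Wu \cite{Wu}, by Daniels--van Hoften--Kim--Zhang \cite{DvHKZ}, and, for ramified groups, by van den Hove \cite{vdH}. In \cite{vdH}, the spherical Hecke algebra is viewed as the ring of functions on a stack of Langlands parameters. An eigenform gives a point of its spectrum, and the relations describe Frobenius in terms of this point.

For modular curves, the cotangent space at this point also has an arithmetic meaning. Flach \cite{Flach} attached to each Hecke operator \(T_p\) a global cohomology class for the symmetric square, whose ramification at \(p\) is the \emph{difference} of Frobenius and Verschiebung. He used these classes to bound the adjoint Selmer group. His construction relies on modular units, which are usually absent in higher dimension. In this paper we do two things:
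\begin{enumerate}
\item We construct such classes for Shimura varieties of Hodge type, and compute their ramification.
\item We apply them to the Bloch--Kato conjecture for the adjoint representation and for its Tate twist.
\end{enumerate}

\subsection{Flach classes and derived congruence relations}

Let \(X\) be a Shimura variety of Hodge type and of dimension \(d\), viewed as a variety over \(\IQ\). Let \(\xi\) be an automorphic \(\ell\)-adic local system, and let \(S\) consist of \(\ell\) and the primes where the level is not hyperspecial. Let \(\fm\) be a maximal ideal of the Hecke algebra away from \(S\), with components \(\fm_p\). We assume that the cohomology of \(\xi\) localized at \(\fm\) lives in degree \(d\) and is killed by \(\fm\), and we call it \(H\). This assumption is automatic if \(X\) is proper and \(\xi\) has regular weight.

Let \(p\notin S\), and suppose for the moment that the group is split at \(p\). Let \(s\in\widehat T\) be the Satake parameter. The roots of the Hecke polynomial are the \(p^{d/2}s(\nu)\), where \(\nu\) runs through a minuscule Weyl orbit. We call \(p\) \emph{regular} if, at each place of the reflex field above \(p\), these roots have distinct \(\ell\)-adic logarithms. The Frobenius eigenspaces of \(H\) are then labelled by weights of \(\widehat T\), which gives an action \(r_p\colon \Lie\widehat T\to \End(H)\). A Hecke operator \(f\in\fm_p\) is a function on \(\widehat T\), and so it has a gradient \(\nabla f\in\Lie \widehat T\) at \(s\), with respect to the invariant form given by the Hodge embedding.

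\begin{thm}\label{intro reciprocity}
There is a natural linear map
\[c\colon \fm/\fm^2\to \mathrm{H}^1(\IQ,\End(H)(1))\]
with the following properties, for \(p\notin S\) and \(f\in\fm_p\).
\begin{enumerate}
\item The extension of \(H(-1)\) by \(H\) with class \(c(f)\) is of geometric origin. It is de Rham at \(\ell\) and unramified outside \(S\cup\{p\}\).
\item If \(p\) is regular, the residue of \(c(f)\) at \(p\) is \(\pm r_p(\nabla f)\). In particular, \(\log\Fr_p\in\End(H)\) is the residue of some \(c(f)\).
\end{enumerate}
\end{thm}

See Propositions \ref{unramified} and \ref{at ell} and Theorem \ref{reciprocity}, which also treat non-split primes. The classes are crystalline if \(\ell\) is good in the sense of Definition \ref{good}.

To construct \(c\), we pass to the \(\IG_m\)-torsor \(P\to X\) attached to the Hodge line bundle. The complex \(R\Gamma(P_{\Qbar},\xi)_\fm\) has two cohomology groups, \(H\) and \(H(-1)\), in adjacent degrees. An element of \(\fm\) kills both, so it acts on the complex through an element of \(\Ext^1(H(-1),H)\). This element is \(c(f)\). To compute its residue, we use that \(P\) is pulled back along the Hodge--Tate period map. On each Bruhat cell of the flag variety the torsor is trivial, and \(c(f)\) becomes a multiple of the Kummer class of \(p\). The Igusa stack then matches the cells with the eigenvalues of Frobenius.

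\subsection{Adjoint Selmer groups}

Assume that \(H\) is a semisimple Galois representation. Let \(\fs\subseteq\End(H)\) be the span of the derived Lie algebra of the Galois image. If the monodromy is as large as possible, this is the derived Lie algebra of the dual group. The Bloch--Kato conjecture predicts that \(\mathrm{H}^1_f(\IQ,\fs)=0\), and that de Rham classes in \(\mathrm{H}^1(\IQ,\fs(1))\) with finite ramification come from geometry.

In Definition \ref{defects} we attach a local integer \(\delta_v\geq0\) to each \(v\in S\). For \(v\neq \ell\), it vanishes if the local Galois group has no invariants on \(\fs\). More generally it vanishes if these invariants are accounted for by unrelated constituents of the local representation. For \(v=\ell\), it vanishes if \(\ell\) is good. Thus all \(\delta_v\) vanish for Siegel modular forms of level one, in any genus and for any \(\ell\).

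\begin{thm}\label{intro Selmer}
Assume that \(H\) is semisimple, and that the Frobenius elements at regular primes are dense in an open subgroup of the Galois group. Then
\[\dim \mathrm{H}^1_f(\IQ,\fs)\leq\sum_{v\in S}\delta_v.\]
Suppose moreover that all \(\delta_v\) vanish and that \(\fs\) is odd. Then there is an infinite set of primes \(\Sigma\) such that every class in \(\mathrm{H}^1(\IQ,\fs(1))\) which satisfies the local conditions \(\mathrm{H}^1_f\) outside a finite subset of \(\Sigma\) is the projection of some \(c(f)\). In particular, it is of geometric origin.
\end{thm}

The precise statements are Theorems \ref{Selmer} and \ref{geometric origin}. The density hypothesis holds, for example, if the monodromy is large or if \(H\) has the maximal possible number of Hodge--Tate weights; see Lemma \ref{criterion}.

\subsection{Earlier work}

The cycles underlying \cite{Flach} were also found by Mildenhall \cite{Mildenhall}. The view of Flach's classes as a derivation on the Hecke algebra is due to Mazur, and was developed by Weston \cite{WestonThesis,Weston}, who also treated higher weights; see also \cite{DP}. Wang \cite{Wang1,Wang2} constructed Flach systems without modular units on products of Shimura curves and on quaternionic surfaces. Euler systems for the adjoint of a modular form were obtained by Loeffler--Zerbes \cite{LZ} and by Sangiovanni Vincentelli--Skinner. The latter authors are developing a method based on Eisenstein series for unitary groups, cf.~\cite{BSV}. We know of no earlier Flach system for a group with a simple factor of absolute rank greater than one.

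Adjoint Selmer groups have also been studied through the Taylor--Wiles method. For \(\mathrm{GL}_n\) over CM fields, their vanishing is known under hypotheses on the image by Newton--Thorne \cite{NT} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW}. Where those results apply, they are stronger than the first part of Theorem \ref{intro Selmer}, as we have not been able to remove the terms \(\delta_v\). Our proof uses neither patching nor a transfer to \(\mathrm{GL}_n\). Patching does not construct extensions from geometry, and Theorem \ref{intro reciprocity} and the second part of Theorem \ref{intro Selmer} are our main results. Our classes are realizations of mixed motives. We do not show that they come from higher Chow cycles on \(X\times X\), and like Flach's classes they are not part of a norm compatible family.

\subsection{Outline}

The classes are defined in Section \ref{Sec--Classes}, and their behaviour away from \(p\) is studied in Section \ref{Sec--Local}. Section \ref{Sec--Cells} analyses the Jacquet module of the cohomology by means of Bruhat cells. This leads to the computation of the residue in Section \ref{Sec--Congruence}. The applications to Selmer groups are in Section \ref{Sec--Selmer}.

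\section{The Flach classes}\label{Sec--Classes}

Let \((\mathsf G,\mathsf X)\) be a Shimura datum with reflex field \(\mathsf E\), and fix a Hodge embedding \(\mathsf G\subseteq \mathrm{GSp}(V)\). The Hodge cocharacter \(\mu\) is normalized to have weight \(1\) on \(V^{-1,0}\) and weight \(0\) on \(V^{0,-1}\). Let \(K=\prod_vK_v\subseteq\mathsf G(\IA_f)\) be compact open, and let \(X\) be the canonical model of level \(K\), of dimension \(d\). We view \(X\) over \(\IQ\), so that
\[X_{\Qbar}=\coprod_{\tau\colon \mathsf E\to\Qbar}X_\tau.\]
If \(K\) is not neat, \(X\) is a Deligne--Mumford stack. The results that we quote for neat level then apply after shrinking \(K\) at an auxiliary prime and taking invariants under a finite group.

The tower of Shimura varieties carries a \(\mathsf G(\IA_f)\)-equivariant abelian scheme up to isogeny \(\Aa\). Hence it carries an equivariant line bundle \(\omega=(\det\Lie\Aa)^{-1}\). Let \(P\to X\) be the \(\IG_m\)-torsor of trivializations of \(\omega\).

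Fix a prime \(\ell\) and a finite extension \(L/\IQ_\ell\) with ring of integers \(\Oo\). Let \(\xi\) be an absolutely irreducible representation of \(\mathsf G_L\), and use the same letter for the associated local system. Let \(S\) consist of \(\ell\) and the primes \(v\) for which \(K_v\) is not hyperspecial. For \(p\notin S\), let \(\Hh_p\) be the spherical Hecke algebra over \(L\), and put \(\IT=\bigotimes_{p\notin S}\Hh_p\). Fix a maximal ideal \(\fm\subset\IT\) with residue field \(L\), and put \(\fm_p=\fm\cap\Hh_p\). Then \(\fm/\fm^2=\bigoplus_p\fm_p/\fm_p^2\). We enlarge \(L\) so that it contains all \(\sqrt p\) and the values of all Satake parameters of \(\fm\). This is possible because these have bounded degree over \(\IQ_\ell\). We write \(\Gamma_k\) for the absolute Galois group of a field \(k\), and \(\Fr_p\) for a geometric Frobenius.

The following is in force throughout the paper.

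\begin{ass}\label{assumption}
We have \(\mathrm{H}^i(X_{\Qbar},\xi)_\fm=0\) for \(i\neq d\), and \(H:=\mathrm{H}^d(X_{\Qbar},\xi)_\fm\) is killed by \(\fm\).
\end{ass}

We write \(H=\bigoplus_\tau H_\tau\), and \(\rho\colon\Gamma_\IQ\to\mathrm{GL}(H)\) for the Galois action.

\begin{rmk}
Assumption \ref{assumption} holds if \(\xi\) has regular highest weight and \(\fm\) does not occur in the boundary cohomology. The vanishing follows from \cite{LiSchwermer} and Poincar\'e duality, and interior cohomology is a semisimple Hecke module.
\end{rmk}

The algebra \(\IT\) acts on \(R\Gamma(P_{\Qbar},\xi)\) in the derived category \(D^b_c(\Gamma_\IQ,L)\) of continuous representations. The endomorphisms which vanish on cohomology form a nilpotent ideal. So idempotents lift from cohomology, and we obtain a direct summand
\[D:=R\Gamma(P_{\Qbar},\xi)_\fm.\]
By the Gysin sequence, the only nonzero cohomology groups of \(D\) are \(\mathrm{H}^d(D)=H\) and \(\mathrm{H}^{d+1}(D)=H(-1)\).

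\begin{lem}
For \(f\in\fm\), there is a unique \(c(f)\in\Ext^1_{\Gamma_\IQ}(H(-1),H)\) such that \(f\) acts on \(D\) as the composite
\[D\to H(-1)[-d-1]\xrightarrow{c(f)}H[-d]\to D.\]
The map \(c\) is linear and vanishes on \(\fm^2\).
\end{lem}
\begin{proof}
Consider the triangle \(H[-d]\to D\to H(-1)[-d-1]\). We have \(\Hom(H[-d],D)=\End_{\Gamma_\IQ}(H)\), and \(f\) kills \(H\). So \(f\) factors through a map \(H(-1)[-d-1]\to D\). This map is zero on \(\mathrm{H}^{d+1}\), so it lifts to \(H[-d]\). Both factorizations are unique because negative Ext groups vanish. The composite of two endomorphisms of this form is zero.
\end{proof}

\begin{dfn}
The \emph{Flach class} of \(f\in\fm\) is \(c(f)\in \mathrm{H}^1(\IQ,\End(H)(1))\).
\end{dfn}

Up to sign, \(c(f)\) is the class of the extension
\begin{equation}\label{extension}
0\to H\to \Ee(f)\to H(-1)\to0,\qquad \Ee(f):=\mathrm{H}^d\big(\cone(f\colon D\to D)\big).
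\end{equation}
Here and below, all undetermined signs depend only on conventions.

\begin{rmk}
On a modular curve, \(\omega^{12}\) is trivialized by the discriminant \(\Delta\). The failure of this trivialization to be Hecke equivariant is measured by the unit \(\Delta(z)/\Delta(pz)\), from which Flach's class is built. Working on \(P\) removes the need for a trivialization.
\end{rmk}

\section{Local conditions}\label{Sec--Local}

In this section, we fix \(p\notin S\) and \(f\in\fm_p\), and study \(c(f)\) at a prime \(v\neq p\).

First let \(v\neq\ell\). Let \(\mathscr X/\IZ_v\) be the normalization in \(X_{\IQ_v}\) of an integral Siegel moduli space. The Hecke correspondences away from \(v\) extend to finite \'etale correspondences of \(\mathscr X\), and \(\omega\) and \(\xi\) extend equivariantly. If \(K_v\) is hyperspecial, we may take \(\mathscr X\) to be smooth \cite{Kisin,KimMP}. Whether or not \(X\) is proper, the natural map
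\begin{equation}\label{nearby}
R\Gamma(X_{\Qbar_v},\xi)\to R\Gamma(\mathscr X_{\overline{\IF}_v},R\Psi\xi)
\end{equation}
is an isomorphism \cite[\S4]{LanStroh}. By the Gysin triangle, the same holds for \(P\).

\begin{prop}\label{unramified}
The representation \(H\) is unramified outside \(S\), and \(\Ee(f)\) is unramified outside \(S\cup\{p\}\).
\end{prop}
\begin{proof}
For \(v\notin S\) we have \(R\Psi\xi=\xi\), which gives the first claim. If also \(v\neq p\), then \(R\Gamma(P_{\Qbar_v},\xi)\) together with its endomorphism \(f\) is inflated from \(\Gamma_{\IF_v}\). Hence so is the cone of \(f\).
\end{proof}

Now let \(v\in S\setminus\{\ell\}\). Call two irreducible representations of \(\Gamma_{\IQ_v}\) \emph{linked} if they differ by an integral Tate twist. By local duality and the Euler characteristic formula, all Ext groups between unlinked irreducibles vanish. So every object of \(D^b_c(\Gamma_{\IQ_v},L)\) decomposes functorially according to the linkage classes \(\beta\). We also have \(X_{\IQ_v}=\coprod_{w}X_w\), where \(w\) runs over the places of \(\mathsf E\) above \(v\). This gives a decomposition \(H=\bigoplus_{w,\beta}H_{w,\beta}\), whose summands we call the \emph{blocks of \(H\) at \(v\)}.

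\begin{prop}\label{bad primes}
If \(z\in\End(H)\) acts by a scalar on each block at \(v\), then \(\tr(z\,c(f))\in \mathrm{H}^1(\IQ_v,L(1))\) vanishes.
\end{prop}
\begin{proof}
We may assume that \(z\) is the projector onto \(H_{w,\beta}\). Write \(\Gamma=\Gamma_{\IQ_v}\), with inertia subgroup \(I\). Since \(\mathrm{H}^1(\Gamma,L(1))\) is spanned by the Kummer class of \(v\), it injects into \(\mathrm{H}^1(I',L(1))\) for every open \(I'\subseteq I\).

Consider the stable \(\infty\)-category of pairs \((M,\eta)\), with \(M\in D^b_c(\Gamma,L)\) and \(\eta\colon M\to M(1)[2]\). Let \(\Gg\) be a constructible complex on the geometric special fibre of the part of \(\mathscr X\) over \(w\), equivariant for \(\Gamma\) and for \(\mathsf G(\IA_f^S)\). It defines a pair \((R\Gamma(\Gg),c_1(\omega))\), on which \(\IT\) acts up to homotopy. Let \((M(\Gg),\eta)\) be the summand cut out by \(\fm\) and \(\beta\). The operator \(1+f\) is an automorphism of this pair, and so defines an action of \(\IZ\) on it. Thus \(\eta\) becomes a morphism of dualizable \(\IZ\times\Gamma\)-equivariant complexes, and it has a trace
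\[\theta(\Gg)\in \mathrm{H}^2(\IZ\times\Gamma,L(1))=\mathrm{H}^2(\Gamma,L(1))\oplus \mathrm{H}^1(\Gamma,L(1)).\]
Let \(\theta_1(\Gg)\) be its second component. Given a fibre sequence of equivariant complexes, we can carry out the same construction in the \(\infty\)-category of fibre sequences of pairs. So \(\theta_1\) is additive, by the additivity of traces \cite{May,GPS}.

Suppose that \(\Gg\) is a sheaf on which an open subgroup \(I'\subseteq I\), normal in \(\Gamma\), acts trivially. Since \(\omega\) is defined on \(\mathscr X_{\IF_v}\), the pair \((M(\Gg),\eta)\) and its automorphism are inflated from \(\Gamma/I'\). Hence \(\theta_1(\Gg)\) restricts to zero on \(I'\), and so \(\theta_1(\Gg)=0\). The complex \(R\Psi\xi\) is a finite equivariant extension of shifts of such sheaves: use the truncations, and then the kernels of the powers of the monodromy operator on each \(R^i\Psi\xi\). Therefore \(\theta_1(R\Psi\xi)=0\).

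By \eqref{nearby}, we have \(M(R\Psi\xi)=H_{w,\beta}[-d]\), and \(\IZ\) acts trivially on it. So \(\eta\) is an element of
\[\mathrm{H}^2(\Gamma,\End(H_{w,\beta})(1))\oplus \mathrm{H}^1(\Gamma,\End(H_{w,\beta})(1)).\]
Up to twist and shift, the cone of \(\eta\) is the corresponding summand of \(D\). The generator of \(\IZ\) acts on this cone as the identity plus or minus the second component of \(\eta\). It also acts as \(1+f\). So this component is \(\pm\) the \((w,\beta)\)-part of \(c(f)\), and \(\tr(z\,c(f))=\pm\theta_1(R\Psi\xi)=0\).
\end{proof}

It remains to treat \(v=\ell\).

\begin{dfn}\label{good}
The prime \(\ell\) is \emph{good} if \(K_\ell\) is hyperspecial and one of the following holds: \(X\) is proper; \(\xi\) is trivial; or \(\mathsf G\subseteq\mathrm{GSp}(V)\) is defined by a PEL datum for which \(\ell\) is a good prime in the sense of \cite{Lan}.
\end{dfn}

We use the comparison theorems of \(\ell\)-adic Hodge theory at the level of complexes \cite{Bei12,Bei13}; see also \cite{DN}. The de Rham comparison is functorial in the variety. The crystalline comparison applies to complements of relative normal crossings divisors in smooth proper \(\IZ_\ell\)-schemes, and is functorial for morphisms which extend to these compactifications. Consequently, the cone of a linear combination of pullback maps has de Rham cohomology, and has crystalline cohomology in the second situation.

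\begin{prop}\label{at ell}
There are morphisms \(g_i\colon Y'\to Y\) of smooth \(\IQ\)-varieties, and scalars \(a_i\in L\), such that \(\Ee(f)\) is a subquotient of a Tate twist of the cohomology of
\[\cone\Big(\sum_i a_ig_i^*\colon R\Gamma(Y_{\Qbar},L)\to R\Gamma(Y'_{\Qbar},L)\Big).\]
In particular, \(\Ee(f)\) is de Rham at \(\ell\). If \(\ell\) is good, it is crystalline.
\end{prop}

Thus \(\Ee(f)\) is a subquotient of the realization of a geometric mixed motive with coefficients in \(L\). This is what we mean by \emph{geometric origin}.

\begin{proof}
The representation \(\Ee(f)\) is a summand of the cohomology of the cone of \(f\) on all of \(R\Gamma(P_{\Qbar},\xi)\). This remains true after shrinking \(K\) at a prime other than \(p\) and \(\ell\), so we may assume that \(K^{p,\ell}\) is neat. Write \(f=\sum_ib_i1_{g_iK_p}\), and let \(P'\) be the analogue of \(P\) for a sufficiently small level at \(p\). The map
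\[\sum_i b_ig_i^*\colon R\Gamma(P_{\Qbar},\xi)\to R\Gamma(P'_{\Qbar},\xi)\]
is \(f\) followed by a split injection. So its cone contains the cone of \(f\) as a summand.

Choose an abelian scheme representing \(\Aa\), and let \(u\colon\Aa^j\to X\) be its \(j\)-th power. Since \(V\) is faithful and self-dual up to the similitude character, \(\xi\) is a summand of \(R^ju_*L(k)\) for some \(j\) and \(k\). This is compatible with each \(g_i\) up to a power of \(p\). Put \(Y=\Aa^j\times_XP\) and \(Y'=\Aa^j\times_XP'\). After multiplying the quasi-isogenies attached to the \(g_i\) by a power of \(p\), we get morphisms \(g_i\colon Y'\to Y\). We let \(a_i\) be \(b_i\) times the compensating power of \(p\). The \(g_i\) respect the Leray filtration, and they commute with multiplication by \(2\) on \(\Aa^j\), which acts by \(2^n\) on \(R^nu_*L\). So the Leray spectral sequence of the cone degenerates, and the first claim follows.

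Suppose that \(\ell\) is good. Then \(Y\) and \(Y'\) have smooth proper compactifications over \(\IZ_\ell\), with normal crossings boundary, to which the \(g_i\) extend. Indeed, we compactify \(P\) fibrewise by \(\mathbb P(\Oo_X\oplus\omega)\), and this suffices if \(X\) is proper. If \(\xi\) is trivial, we take \(j=0\) and use the toroidal compactifications of \cite{MP}. In the PEL case we use the compactified Kuga families of \cite[Theorem 2.15]{Lan}. In the last two cases the cone decomposition for \(Y'\) is chosen sufficiently fine. The bundle \(\omega\) extends by means of the semi-abelian scheme, compatibly with quasi-isogenies of degree prime to \(\ell\).
\end{proof}

\section{Bruhat cells and Jacquet modules}\label{Sec--Cells}

Fix \(p\notin S\), an embedding \(\Qbar\to\Qbar_p\), and an embedding \(\tau\). Let \(C\) be the completion of \(\Qbar_p\). The group \(G=\mathsf G_{\IQ_p}\) is unramified. Choose a Borel subgroup \(B=TU\) in good position with respect to \(K_p\), with modulus character \(\delta_B\) and relative Weyl group \(W_0\). Let \(F/\IQ_p\) be an unramified extension of degree \(m\) splitting \(T\), and put \(q=p^m\). Let \(\sigma\) be the action of Frobenius on \(X_*(T)\), and put \(\Nm=1+\sigma+\dots+\sigma^{m-1}\).

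Let \(\Omega_\tau\subset X_*(T)\) be the set of cocharacters conjugate to \(-\tau\mu\). Let \(\Fl\) be the corresponding Schubert variety in the \(B_{\mathrm{dR}}^+\)-affine Grassmannian, over \(C\). It is a flag variety of dimension \(d\). It is the union of the \(B\)-orbits \(Z_\nu\) of the \(T\)-fixed points \(x_\nu\), for \(\nu\in\Omega_\tau\). The cell \(Z_\nu\) is an affine space of dimension
\[l(\nu)=\#\{\alpha>0\mid\langle\alpha,\nu\rangle=1\}=\tfrac12\Big(d+\sum_{\alpha>0}\langle\alpha,\nu\rangle\Big).\]
Note that \(l(\nu)\) only depends on \(\Nm\nu\). There is a tautological subbundle of \(V\otimes\Oo_{\Fl}\), whose fibre at \(x_\nu\) is the subspace on which \(\nu\) has weight \(-1\).

Let \(X_\infty\) be the good reduction locus in \(X_{\tau,C}\), with infinite level at \(p\). At each finite level, this locus has the same cohomology as the whole Shimura variety, by \eqref{nearby}. Choose a \(K_\ell\)-stable lattice in \(\xi\), with reductions \(\xi_n\) modulo \(\ell^n\). We need two facts about the Hodge--Tate period map \(\pi_{\mathrm{HT}}\colon X_\infty\to\Fl\).
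\begin{enumerate}
\item[(HT1)] It is equivariant for \(G(\IQ_p)\times W_F\), and invariant under Hecke correspondences away from \(p\). The tautological subbundle pulls back equivariantly to \(\Lie\Aa\otimes\IZ_p(1)\). See \cite{Scholze} and \cite[\S2]{CS}.
\item[(HT2)] It is the base change of the map from the Igusa stack to \(\Bun_G\), compatibly with these actions. Hence the tower \(\Kk=(R\pi_{\mathrm{HT}*}\xi_n)_n\), with its \(G(\IQ_p)\times W_F\)-equivariant structure, is pulled back from \(\Bun_{G,\overline{\IF}_p}\) along the Beauville--Laszlo map. See \cite[Theorem I and \S8.4]{DvHKZ}.
\end{enumerate}

Normalize \(\Art\colon F^\times\to W_F^{\mathrm{ab}}\) to send uniformizers to geometric Frobenius elements. For \(\nu\in X_*(T)\), define
\[\iota_\nu\colon T(\IQ_p)\times W_F\to T(\IQ_p),\qquad (t,w)\mapsto t\cdot N_{F/\IQ_p}\big(\nu(\Art^{-1}w)\big).\]

The next lemma is an instance of the compatibility between constant terms and Hecke operators; compare \cite{BG,Hamann,HHS}. We include a proof because the normalization matters. The Bruhat stratification of \(\Fl\) was used to study coherent cohomology in \cite{BP}.

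\begin{lem}\label{cells}
Let \(\Ff\) be a complex of \(\Oo/\ell^n\)-sheaves on \(\Bun_{G,\overline{\IF}_p}\), and write \(l=l(\nu)\). Then the complex of \(T(\IQ_p)\times W_F\)-representations \(R\Gamma_c(Z_\nu,\Ff)_{U(\IQ_p)}(l)\) is inflated along \(\iota_\nu\), functorially in \(\Ff\) and \(n\).
\end{lem}
\begin{proof}
Consider the maps \(\Bun_G\xleftarrow{\mathfrak p}\Bun_B\xrightarrow{\mathfrak q}\Bun_T\). We use \(!\)-pushforward along stacky maps, as in \cite{GHW,HHS}. The preimage under \(\mathfrak q\) of the neutral component is \([*/B(\IQ_p)]\). Moreover, \(Z_\nu\) is the intersection of \(\Fl\) with the semi-infinite orbit through \(x_\nu\) \cite[\S VI.3]{FS}. So \(\Zz=[Z_\nu/B(\IQ_p)\times W_F]\) classifies modifications \(\Ee_0\dashrightarrow\Ee_1\) of \(B\)-bundles at a point of \(\mathrm{Div}^1_F\), with \(\Ee_0\) locally trivial, which have type \(\nu\) as \(T\)-bundles and type \(\Omega_\tau\) as \(G\)-bundles.

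Similarly, \(\Zz_T=[\mathrm{Div}^1_F/T(\IQ_p)]\) classifies the induced modifications of \(T\)-bundles. Let \(b\colon\Zz_T\to\Bun_T\) record the modified bundle. It lands in a component isomorphic to \([*/T(\IQ_p)]\). By Lubin--Tate theory, it is induced by \(\iota_{\varepsilon\nu}\), for a sign \(\varepsilon\) independent of \(T\) and \(\nu\) \cite[\S\S II.2, IX.6]{FS}.

Remembering \(\Ee_1\) gives a map \(\Zz\to\Bun_B\times_{\Bun_T}\Zz_T\). Locally on the target, it is the projection from the product with the cell \(Z_{-\nu}\) of the opposite flag variety. This cell is an affine space of dimension \(d-l\). By the projection formula and base change, the \(!\)-pushforward of \(\Ff|_\Zz\) to \(\Zz_T\) is
\[b^*\mathfrak q_!\mathfrak p^*\Ff\,(l-d)[2l-2d].\]

We can also push forward through \([\mathrm{Div}^1_F/B(\IQ_p)]\). The \(!\)-pushforward along \([*/B(\IQ_p)]\to[*/T(\IQ_p)]\) sends \(M\) to the colimit of the \(M^{U_0}\) along the trace maps, where \(U_0\subset U(\IQ_p)\) runs through the compact open subgroups. This colimit is \(M_{U(\IQ_p)}\otimes\delta_B^{-1}\). Hence
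\[R\Gamma_c(Z_\nu,\Ff)_{U(\IQ_p)}\otimes\delta_B^{-1}(d-l)\]
is inflated along \(\iota_{\varepsilon\nu}\).

Taking \(\Ff\) constant, we see that the character \(\delta_B^{-1}(d-2l)\) is inflated along \(\iota_{\varepsilon\nu}\). Dividing by this character proves the lemma with \(\varepsilon\nu\) in place of \(\nu\). Evaluating the character at \(\Art(p)\) gives
\[q^{2l-d}=\delta_B\big((\Nm\nu)(p)\big)^{-\varepsilon}=q^{\varepsilon(2l-d)}.\]
The argument applies to any unramified group and minuscule class, and for \(\mathrm{GL}_2\) we have \(2l\neq d\). So \(\varepsilon=1\).
\end{proof}

From now on, we restrict the Galois action to the Weil group \(W\) of \(F(\mu_{p^\infty})\), viewed as an abstract group. It contains an element \(\Phi\) lifting \(\Art(p)\), and \(\Phi\) acts on \(H\) as \(\Fr_p^m\). The inertia subgroup of \(W\) has open image in the tame quotient \(\IZ_\ell(1)\).

Let \(T_0\subset T(\IQ_p)\) be the maximal compact subgroup, and \(T_1\) its pro-\(p\) radical. Put \(A=L[T(\IQ_p)/T_0]\). It has a basis \(\theta_\lambda=\lambda(p)\), indexed by \(\lambda\in X_*(T)^\sigma\). Let \(M=(M_n)_n\) be a tower of complexes of smooth \(B(\IQ_p)\)-representations over \(\Oo/\ell^n\), with a commuting action of \(W\). We define its normalized Jacquet module by
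\[J(M)=\delta_B^{-1/2}\otimes\Big(L\otimes_\Oo R\varprojlim_n\,\big((M_n)_{U(\IQ_p)}\big)^{T_1}\Big)^{T_0/T_1}.\]
This is an exact functor to complexes of \(A[W]\)-modules.

\begin{cor}\label{Frobenius on cells}
On the cohomology of \(J(R\Gamma_c(Z_\nu,\Kk))\), we have \(\Phi=q^{d/2}\theta_{\Nm\nu}\).
\end{cor}
\begin{proof}
By (HT2) and Lemma \ref{cells}, \(\Phi\) acts as \(q^{l}\cdot(\Nm\nu)(p)\) before the twist by \(\delta_B^{-1/2}\). The value of this character at \((\Nm\nu)(p)\) is \(q^{l-d/2}\).
\end{proof}

Write \(\Hh_p\cong A^{W_0}\), \(f\mapsto\widehat f=\sum_\lambda f_\lambda\theta_\lambda\), for the Satake isomorphism. Let \(\pi\) be the irreducible spherical representation attached to \(\fm_p\). Choose an unramified character \(s\) of \(T(\IQ_p)\) such that \(\pi\) embeds into the normalized induction \(\Ind_B^G s\). We write \(s(\lambda)=s(\lambda(p))\), and we also view \(s\) as a maximal ideal of \(A\) above \(\fm_p\).

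\begin{lem}\label{spherical}
Assume that the stabilizer of \(s\) in \(W_0\) is trivial. Let \(Y\) be \(X\) or \(P\), let \(Y_\infty\) be its pullback to \(X_\infty\), and put \(M_n=R\Gamma(Y_\infty,\xi_n)\). There is a map \(R\Gamma(Y_\tau,\xi)\to J(M)\) in the derived category of \(L[W]\)-modules which commutes with Hecke operators away from \(p\) and intertwines \(f\in\Hh_p\) with \(\widehat f\). It induces isomorphisms
\[\mathrm{H}^i(Y_\tau,\xi)_{\fm_p}\cong \mathrm{H}^i(J(M))_s.\]
\end{lem}
\begin{proof}
For any smooth \(G(\IQ_p)\)-representation, the map from the \(K_p\)-invariants to the Jacquet module intertwines a Hecke operator with its Satake transform. Applying this termwise to an injective resolution of the tower \(M\) gives the desired map.

Let \(I_1\subset K_p\) be a pro-\(p\) Iwahori subgroup adapted to \(B\), and let \(N\) be a smooth \(G(\IQ_p)\)-representation on a \(\IZ[\frac1p]\)-module. By Jacquet's lemma, \((N_{U(\IQ_p)})^{T_1}\) is the localization of \(N^{I_1}\) at \([I_1tI_1]\), for \(t\) strictly dominant. This operator is already invertible, by the braid and quadratic relations \cite{Vigneras}. So the cohomology of \(J(M)\) is the cohomology at Iwahori level. In other words, \(\mathrm{H}^i(J(M))=r_U(\Pi)^{T_0}\). Here \(\Pi\) is the admissible representation given by the colimit of \(\mathrm{H}^i(Y_\tau,\xi)\) over all levels at \(p\), and \(r_U\) is the normalized Jacquet functor.

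It remains to see that \(\Pi^{K_p}_{\fm_p}\to r_U(\Pi)^{T_0}_s\) is bijective for all admissible \(\Pi\). Both sides are exact and only depend on the Iwahori invariants, so we may extend scalars to \(\overline L\) and assume that \(\Pi\) is irreducible. The character \(s\) occurs exactly once in \(r_U(\Ind_B^Gs)\). By Frobenius reciprocity, both sides therefore vanish unless \(\Pi=\pi\), in which case both are lines. The map is then nonzero, because the spherical vector of \(\Ind_B^Gs\) does not vanish at the identity.
\end{proof}

\section{Derived congruence relations}\label{Sec--Congruence}

We keep the notation of Section \ref{Sec--Cells}. Put
\[\fa_p=(X^*(T)\otimes L)^\sigma=\Hom(X_*(T)^\sigma,L),\]
which is the \(\sigma\)-invariant part of \(\Lie\widehat T\). For \(y\in\fa_p\), the number \(\langle\nu,y\rangle=\frac1m\langle\Nm\nu,y\rangle\) only depends on \(\Nm\nu\). The \(\ell\)-adic logarithm, with \(\log\ell=0\), gives an element \(\log s\in\fa_p\).

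\begin{dfn}\label{regular}
A prime \(p\notin S\) is \emph{regular} if \(\langle\nu,\log s\rangle\neq\langle\nu',\log s\rangle\) for every \(\tau\) and all \(\nu,\nu'\in\Omega_\tau\) with \(\Nm\nu\neq\Nm\nu'\).
\end{dfn}

Define \(\kappa\colon X_*(T)\to X^*(T)\) by \(\kappa(\lambda)=\sum_\chi\langle\lambda,\chi\rangle\chi\), where \(\chi\) runs through the weights of \(V\) with multiplicity. This map is \(\sigma\)-equivariant and symmetric. It is positive definite because \(V\) is faithful. The \emph{gradient} of \(f\in\fm_p\) is
\[\nabla f=\sum_\lambda f_\lambda\, s(\lambda)\,\kappa(\lambda)\in\fa_p.\]

\begin{lem}\label{gradient}
If \(p\) is regular, then \(s\) has trivial stabilizer in \(W_0\), and \(\nabla\colon\fm_p/\fm_p^2\to\fa_p\) is an isomorphism.
\end{lem}
\begin{proof}
If \(w\in W_0\) fixes \(s\), then regularity gives \(w\Nm\nu=\Nm\nu\) for all \(\nu\in\bigcup_\tau\Omega_\tau\). The cocharacter \(\mu\) is nontrivial on each \(\IQ\)-simple factor of \(\mathsf G^{\mathrm{ad}}\). So this union spans \(X_*(T_{\mathrm{ad}})_\IQ\), and its norms span \(X_*(T_{\mathrm{ad}})^\sigma_\IQ\). As \(W_0\) acts faithfully on the latter space, \(w=1\).

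It follows that \(A^{W_0}\to A\) is \'etale at \(s\). Hence \(f\mapsto\sum_\lambda f_\lambda s(\lambda)\lambda\) identifies \(\fm_p/\fm_p^2\) with \(X_*(T)^\sigma\otimes L\). Finally, \(\kappa\) identifies this space with \(\fa_p\).
\end{proof}

Let \(t_\ell\) be the projection from the inertia group at \(p\) to \(\IZ_\ell(1)\). Since \(H\) is unramified at \(p\), the restriction to inertia of a class \(c\in \mathrm{H}^1(\IQ_p,\End(H)(1))\) has the form \(t_\ell\cdot\res_p(c)\). The \emph{residue} \(\res_p(c)\) is an endomorphism of \(H\) commuting with \(\Fr_p\).

\begin{thm}\label{reciprocity}
Let \(p\) be regular.
\begin{enumerate}
\item For each \(\tau\) we have \(H_\tau=\bigoplus_{\lambda\in\Nm\Omega_\tau}H_{\tau,\lambda}\), where \(\Fr_p^m\) acts on \(H_{\tau,\lambda}\) by the scalar \(q^{d/2}s(\lambda)\).
\item Define \(r_p\colon\fa_p\to\End(H)\) by letting \(y\) act on \(H_{\tau,\Nm\nu}\) by \(\langle\nu,y\rangle\). Then, for all \(f\in\fm_p\),
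\[\res_p(c(f))=\pm\, r_p(\nabla f).\]
\end{enumerate}
\end{thm}
\begin{proof}
Fix \(\tau\). Let \(\mathcal P\to\Fl\) be the \(\IG_m\)-torsor attached to the inverse determinant of the tautological subbundle. Let \(\Qq\) be the tower of direct images of the constant sheaves \(\Oo/\ell^n\) along this map. The group \(W\) acts trivially on \(\IZ_p(1)\). So by (HT1), \(P_\infty\) is the pullback of \(\mathcal P\), equivariantly for \(G(\IQ_p)\times W\) and for Hecke correspondences away from \(p\). Thus the cohomology of \(P_\infty\) is \(R\Gamma(\Fl,\Kk\otimes\Qq)\).

Choose an integral Hecke operator \(h\notin\fm\) away from \(p\), such that inverting \(h\) in \(\mathrm{H}^*(X_{\Qbar},\xi)_{\fm_p}\) gives the localization at \(\fm\). It acts on \(\Kk\). For a locally closed union of cells \(Z\subseteq\Fl\), put
\[C(Z)=J\big(R\Gamma_c(Z,\Kk)\big)_s[h^{-1}],\qquad D(Z)=J\big(R\Gamma_c(Z,\Kk\otimes\Qq)\big)_s[h^{-1}].\]
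These are complexes of \(A_s[W]\)-modules. They satisfy excision in \(Z\), compatibly with the Gysin triangles
\[C(Z)\to D(Z)\to C(Z)(-1)[-1].\]
By Lemmas \ref{spherical} and \ref{gradient}, we have \(C(\Fl)=H_\tau[-d]\), and \(D(\Fl)\) is the \(\tau\)-part of \(D\), with \(f\) acting as \(\widehat f\). The ideal \(\fm_p\) generates the maximal ideal of \(A_s\), so \(A\) acts on \(H_\tau\) through \(s\).

\emph{Step 1: the Bruhat filtration degenerates.}
Let \(\Fl_l\) be the union of the cells of dimension at most \(l\), which is closed. We have triangles
\begin{equation}\label{excision}
\bigoplus_{l(\nu)=l}C(Z_\nu)\to C(\Fl_l)\to C(\Fl_{l-1}).
\end{equation}
By Corollary \ref{Frobenius on cells}, \(\Phi-q^{d/2}\theta_{\Nm\nu}\) kills the cohomology of \(C(Z_\nu)\). Hence the product of these operators over the \(\nu\) with \(l(\nu)<l\) kills the cohomology of \(C(\Fl_{l-1})\). Cells of different dimensions have different norms. By regularity, \(\theta_{\Nm\nu}-\theta_{\Nm\nu'}\) is then a unit in \(A_s\). So the connecting maps in the long exact sequence of \eqref{excision} vanish.

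Therefore all \(C(\Fl_l)\) and \(C(Z_\nu)\) are concentrated in degree \(d\). Their cohomology groups \(H(\Fl_l)\) and \(H(Z_\nu)\) are subquotients of \(H_\tau\). On \(H(Z_\nu)\), the algebra \(A\) acts through \(s\), and \(\Phi\) acts by \(q^{d/2}s(\Nm\nu)\). The graded pieces of the filtration have no eigenvalue of \(\Phi\) in common. This proves (1), and it identifies \(H_{\tau,\lambda}\) with \(\bigoplus_{\Nm\nu=\lambda}H(Z_\nu)\).

\emph{Step 2: reduction to a cell.}
Let \(Z\) be one of the \(\Fl_l\) or \(Z_\nu\). Since \(\widehat f\) kills \(H(Z)\), the group \(\mathrm{H}^d\) of the cone of \(\widehat f\) on \(D(Z)\) is an extension of \(W\)-representations
\[0\to H(Z)\to\Ee(Z)\to H(Z)(-1)\to0.\]
For \(Z=\Fl\), this is the \(\tau\)-part of \eqref{extension}. For \(l=l(\nu)\), there are maps of extensions
\[\Ee(\Fl)\twoheadrightarrow\Ee(\Fl_l)\hookleftarrow\Ee(Z_\nu).\]
The residue can be read off from the action of the inertia subgroup of \(W\). So \(\res_p(c(f))\) preserves \(H_\tau\), and on the subquotient \(H(Z_\nu)\) it induces the residue of \(\Ee(Z_\nu)\), up to sign. It also commutes with \(\Phi\), and hence preserves each \(H_{\tau,\lambda}\). It thus suffices to show that the residue of \(\Ee(Z_\nu)\) is the scalar \(\pm\langle\nu,\nabla f\rangle\).

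\emph{Step 3: the computation on a cell.}
The cell \(Z_\nu\) is a single \(U\)-orbit, and unipotent groups have no characters. So the restriction of \(\mathcal P\) to \(Z_\nu\) is \(Z_\nu\times\mathcal P_{x_\nu}\), equivariantly for \(B\) and over \(F\). The weights of \(\nu\) on \(V\) are \(0\) and \(-1\). Hence \(T\) acts on \(\mathcal P_{x_\nu}\cong\IG_{m,F}\) through the character
\[-\sum_{\langle\nu,\chi\rangle=-1}\chi=\kappa(\nu).\]
Let \(Q=R\Gamma(\IG_{m,C},L)\), with \(T(\IQ_p)\) acting by translation through \(\kappa(\nu)\). This complex, and each of its analogues modulo \(\ell^n\), is an extension of two shifted characters which are trivial on \(T(\IQ_p)\). By d\'evissage, tensoring with it commutes with \(J\) and with localization at \(s\). We obtain
\[D(Z_\nu)=H(Z_\nu)[-d]\otimes Q,\]
with the diagonal action of \(T(\IQ_p)/T_0\times W\).

The point \(1\in\IG_m\) splits \(Q\) as \(L\oplus L(-1)[-1]\) over \(W\). The splittings given by \(1\) and by \(a\in F^\times\) differ by the Kummer class \([a]\in\Ext^1(L(-1),L)\). So translation by \(a\) acts on \(Q\) as \(1\pm[a]\). Consequently, \(\theta_\lambda\) acts on \(D(Z_\nu)\) as \(s(\lambda)\big(1\pm\langle\lambda,\kappa(\nu)\rangle[p]\big)\). Since \(\sum_\lambda f_\lambda s(\lambda)=0\) and \(\kappa\) is symmetric, \(\widehat f\) acts as
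\[\pm\sum_\lambda f_\lambda s(\lambda)\langle\lambda,\kappa(\nu)\rangle\,[p]=\pm\langle\nu,\nabla f\rangle\,[p].\]
The Kummer class of \(p\) has residue \(1\), which proves (2).
\end{proof}

\begin{cor}\label{logarithm}
If \(p\) is regular, then every element of \(r_p(\fa_p)\) is the residue of \(c(f)\) for some \(f\in\fm_p\). Moreover, \(\log\rho(\Fr_p)\in r_p(\fa_p)\).
\end{cor}
\begin{proof}
The first claim follows from Theorem \ref{reciprocity} and Lemma \ref{gradient}. Let \(\psi\in\fa_p\) be the similitude character, so that \(\langle\nu,\psi\rangle=-1\) for all \(\nu\in\Omega_\tau\). By Theorem \ref{reciprocity}(1), we have \(\log\rho(\Fr_p)=r_p\big(\log s-\tfrac d2\log(p)\,\psi\big)\).
\end{proof}

\section{Selmer groups}\label{Sec--Selmer}

Let \(\Gamma_S\) be the Galois group of the maximal extension of \(\IQ\) unramified outside \(S\) and \(\infty\). We need a sufficient supply of regular primes:
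\begin{enumerate}
\item[(R)] The closure in \(\Gamma_S\) of the set of Frobenius elements at regular primes contains an open subgroup.
\end{enumerate}
Let \(N\) be the common cardinality of the sets \(\Omega_\tau\), which is the degree of the Hecke polynomial.

\begin{lem}\label{criterion}
Let \(\mathsf E'\supseteq\mathsf E\) be a Galois number field splitting \(\mathsf G\). Let \(r\) be an \(\ell\)-adic representation of \(\Gamma_{\mathsf E'}\), unramified almost everywhere, such that:
\begin{enumerate}
\item for almost all places \(w\mid p\) of degree one, the eigenvalues of \(r(\Fr_w)\) are among the roots \(p^{d/2}s(\nu)\) of the Hecke polynomial at \(w\);
\item after extending scalars, the Lie algebra of the image of \(r\) contains an element with \(N\) distinct eigenvalues.
\end{enumerate}
Then \textup{(R)} holds.
\end{lem}
\begin{proof}
Having at least \(N\) distinct eigenvalues is a nonempty Zariski open condition on the Lie algebra. Let \(\Gamma'\subseteq\Gamma_{\mathsf E'}\) be a small open subgroup which is normal in \(\Gamma_\IQ\). The \(g\in\Gamma'\) such that \(\log r(\gamma g\gamma^{-1})\) has at least \(N\) distinct eigenvalues for all \(\gamma\in\Gamma_\IQ\) form a dense open subset. Almost every prime with Frobenius in this subset is regular by (1). We conclude by the Chebotarev density theorem.
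\end{proof}

By the Eichler--Shimura relations \cite{DvHKZ,vdH}, condition (1) holds for \(r=H_\tau\). By Sen's theorem, condition (2) holds if \(r\) has \(N\) distinct Hodge--Tate weights for some embedding of \(\mathsf E'\) into \(\overline L\).

From now on, we assume that \(H\) is a semisimple representation of \(\Gamma_\IQ\). This is expected in general, and it follows from the Eichler--Shimura relations under suitable hypotheses on the image \cite{Nekovar}. Let \(\fg\subseteq\End(H)\) be the \(L\)-span of the Lie algebra of \(\rho(\Gamma_\IQ)\), and put \(\fs=[\fg,\fg]\). Then \(\fg\) is reductive and \(\fs\) is semisimple. The trace form of \(H\) is nondegenerate on \(\fs\). So \(\fs\) is self-dual, and orthogonal projection \(\End(H)\to\fs\) is Galois equivariant. Let \(c_\fs(f)\in \mathrm{H}^1(\IQ,\fs(1))\) be the projection of \(c(f)\).

We use the local conditions \(\mathrm{H}^1_e\subseteq \mathrm{H}^1_f\subseteq \mathrm{H}^1_g\) of \cite[\S3]{BK}.

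\begin{dfn}\label{defects}
For \(v\in S\setminus\{\ell\}\), let \(\mathfrak z_v\subseteq\fs^{\Gamma_{\IQ_v}}\) be the space of elements acting by a scalar on each block of \(H\) at \(v\). Put
\[\delta_v=\dim\fs^{\Gamma_{\IQ_v}}-\dim\mathfrak z_v.\]
Put \(\delta_\ell=0\) if \(\ell\) is good, and \(\delta_\ell=\dim D_{\mathrm{cris}}(\fs)^{\varphi=1}\) otherwise.
\end{dfn}

For example, for a cuspidal elliptic modular form and \(v\neq\ell\), we have \(\delta_v=0\) unless the semisimplification of the local representation at \(v\) is scalar.

\begin{lem}\label{orthogonality}
For each \(v\in S\), there is a subspace \(\Ll_v\subseteq \mathrm{H}^1_f(\IQ_v,\fs)\) of codimension \(\delta_v\) which is orthogonal to all \(c_\fs(f)\) under the local Tate pairing.
\end{lem}
\begin{proof}
By linearity, we may assume that \(f\in\fm_p\) for some \(p\notin S\). Let \(v\neq\ell\), so that \(\dim \mathrm{H}^1_f(\IQ_v,\fs)=\dim\fs^{\Gamma_{\IQ_v}}\). Let \(\phi\colon\Gamma_{\IQ_v}\to L\) be a nonzero unramified homomorphism, and let \(\Ll_v\) be the image of \(\mathfrak z_v\) under \(z\mapsto z\phi\). This map is injective, as one sees by taking traces on the blocks. The pairing of \(z\phi\) with \(c_\fs(f)\) is \(\phi\cup\tr(z\,c(f))\), which vanishes by Proposition \ref{bad primes}.

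If \(\ell\) is good, then \(c_\fs(f)\) lies in \(\mathrm{H}^1_f\) at \(\ell\) by Proposition \ref{at ell}, and we take \(\Ll_\ell=\mathrm{H}^1_f(\IQ_\ell,\fs)\). Otherwise it lies in \(\mathrm{H}^1_g\), and we take \(\Ll_\ell=\mathrm{H}^1_e(\IQ_\ell,\fs)\). The orthogonality and the codimension are given by \cite[Proposition 3.8 and Corollary 3.8.4]{BK}.
\end{proof}

The next proof follows Flach's use of global duality.

\begin{thm}\label{Selmer}
Assume that \(H\) is semisimple and that \textup{(R)} holds. Then \(\dim \mathrm{H}^1_f(\IQ,\fs)\leq\sum_{v\in S}\delta_v\).
\end{thm}
\begin{proof}
Let \(e\colon\Gamma_S\to\fs\) be a cocycle whose localization lies in \(\Ll_v\) for all \(v\in S\). It suffices to show that its class vanishes.

Let \(p\) be regular. By Corollary \ref{logarithm}, there is \(f\in\fm_p\) with \(\res_p(c(f))=\log\rho(\Fr_p)\). The local Tate pairings of \(e\) with \(c_\fs(f)\) sum to zero. They vanish at the primes in \(S\) by Lemma \ref{orthogonality}. They vanish outside \(S\cup\{p\}\), since both classes are unramified there by Proposition \ref{unramified}. So the pairing at \(p\) vanishes as well. As \(e\) is unramified at \(p\), this says that
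\[\tr\big(e(\Fr_p)\log\rho(\Fr_p)\big)=0.\]
This holds for every Frobenius element above \(p\). By (R) and continuity, there is an open subgroup \(\Gamma'\subseteq\Gamma_S\) with \(\tr(e(g)\log\rho(g))=0\) for all \(g\in\Gamma'\).

Let \(g'\in\Gamma'\cap\ker\rho\). Then \(e(g'g)=e(g')+e(g)\) and \(\rho(g'g)=\rho(g)\), so \(\tr(e(g')\log\rho(g))=0\) for all \(g\in\Gamma'\). These logarithms span \(\fg\), and the trace form is nondegenerate on \(\fs\). Hence \(e(g')=0\).

Thus \(e|_{\Gamma'}\) is inflated from the compact \(\ell\)-adic Lie group \(\rho(\Gamma')\). Its derived Lie algebra is semisimple and has no invariants on \(\fs\). By Whitehead's theorem, the Hochschild--Serre spectral sequence and Lazard's comparison theorem, \(\mathrm{H}^1(\rho(\Gamma'),\fs)=0\). So the class of \(e\) vanishes on \(\Gamma'\). Restriction to an open subgroup is injective, so the class is zero.
\end{proof}

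We now turn to the Tate twist. Call a regular prime \(p\) \emph{very regular} if \(\fs^{\Fr_p}\subseteq r_p(\fa_p)\).

\begin{lem}\label{very regular}
There is a dense Zariski open subset \(\fg^\circ\subseteq\fg\) such that every regular prime \(p\) with \(\log\rho(\Fr_p)\in\fg^\circ\) is very regular. In particular, \textup{(R)} implies that there are infinitely many very regular primes.
\end{lem}
\begin{proof}
We work over \(\overline L\). Choose a Cartan subalgebra \(\fc\subseteq\fg\), and a basis of each \(H_\tau\) consisting of eigenvectors for \(\fc\). Let \(p\) be regular, and suppose that \(x=\log\rho(\Fr_p)\) is regular semisimple in \(\fg\). After conjugating by an element of the connected group with Lie algebra \(\fs\), we have \(x\in\fc\), and so \(\fs^{\Fr_p}\subseteq\fc\).

The \(H_{\tau,\lambda}\) are the eigenspaces of \(x\) on \(H_\tau\). Hence \(r_p(\fa_p)\) consists of diagonal matrices. It is determined by the action of \(\sigma\) on the root datum, and by a labelling of the basis vectors by elements of the \(\Omega_\tau\). So it belongs to a finite list of subspaces \(\fa\), independent of \(p\). It contains \(x\) by Corollary \ref{logarithm}. If \(x\) avoids those intersections \(\fa\cap\fc\) which are proper in \(\fc\), it follows that \(\fc\subseteq r_p(\fa_p)\). We therefore let \(\fg^\circ\) consist of the regular semisimple elements with no conjugate in these proper subspaces.
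\end{proof}

Let \(\fs^+\) be the subspace fixed by a complex conjugation. We say that \(\fs\) is \emph{odd} if
\[\dim\fs^+=\dim D_{\mathrm{dR}}(\fs)/\mathrm{Fil}^0.\]
This holds if complex conjugation acts by a split involution and the Hodge--Tate cocharacter is regular, since both sides are then the number of positive roots. For a finite set of primes \(\Sigma\), let \(\mathrm{H}^1_{f,\Sigma}(\IQ,\fs(1))\) be the group of classes which lie in \(\mathrm{H}^1_f\) at all primes outside \(\Sigma\).

\begin{thm}\label{geometric origin}
Assume that \(H\) is semisimple, that \textup{(R)} holds, and that \(\delta_v=0\) for all \(v\in S\). Let \(\Sigma\) be a finite set of very regular primes. Then the sequence
\[0\to \mathrm{H}^1_f(\IQ,\fs(1))\to \mathrm{H}^1_{f,\Sigma}(\IQ,\fs(1))\xrightarrow{\ \res\ }\bigoplus_{p\in\Sigma}\fs^{\Fr_p}\to0\]
is exact, and the classes \(c_\fs(f)\) with \(f\in\sum_{p\in\Sigma}\fm_p\) surject onto the last term. If \(\fs\) is odd, then the first term vanishes. In that case every class in \(\mathrm{H}^1_{f,\Sigma}(\IQ,\fs(1))\) has the form \(c_\fs(f)\), and so is of geometric origin.
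\end{thm}
\begin{proof}
Exactness at the first two terms holds by definition. Let \(p\in\Sigma\) and \(f\in\fm_p\). For \(v\in S\) we have \(\Ll_v=\mathrm{H}^1_f(\IQ_v,\fs)\), whose annihilator is \(\mathrm{H}^1_f(\IQ_v,\fs(1))\). By Lemma \ref{orthogonality} and Proposition \ref{unramified}, the class \(c_\fs(f)\) therefore lies in \(\mathrm{H}^1_f\) at every prime other than \(p\). Since \(p\) is very regular, Corollary \ref{logarithm} shows that its residue at \(p\) can be any element of \(\fs^{\Fr_p}\). This proves the surjectivity.

The Galois representation \(\fs\) has no one-dimensional subrepresentation, so \(\mathrm{H}^0(\IQ,\fs)=\mathrm{H}^0(\IQ,\fs(1))=0\). The duality formula for Selmer groups \cite[II.2.2]{FPR} then reads
\[\dim \mathrm{H}^1_f(\IQ,\fs)-\dim \mathrm{H}^1_f(\IQ,\fs(1))=\dim D_{\mathrm{dR}}(\fs)/\mathrm{Fil}^0-\dim\fs^+.\]
The first term is zero by Theorem \ref{Selmer}. So \(\mathrm{H}^1_f(\IQ,\fs(1))=0\) if \(\fs\) is odd. The last claim follows from Proposition \ref{at ell}, since sums, tensor products, duals and subquotients preserve geometric origin.
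\end{proof}

Theorem \ref{intro Selmer} follows from Theorems \ref{Selmer} and \ref{geometric origin} and Lemma \ref{very regular}.

\begin{thebibliography}{DvHKZ}

\bibitem[AHTW]{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne, D.~Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.

\bibitem[Bei12]{Bei12} A.~Beilinson, \emph{\(p\)-adic periods and derived de Rham cohomology}, J. Amer. Math. Soc. 25 (2012).

\bibitem[Bei13]{Bei13} A.~Beilinson, \emph{On the crystalline period map}, Camb. J. Math. 1 (2013).

\bibitem[BK90]{BK} S.~Bloch, K.~Kato, \emph{\(L\)-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BP]{BP} G.~Boxer, V.~Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

\bibitem[BG02]{BG} A.~Braverman, D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).

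\bibitem[BSV]{BSV} A.~Burungale, M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems I: Constructions}, arXiv:2612.00677.

\bibitem[CS17]{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[DvHKZ]{DvHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DP]{DP} H.~Darmon, A.~Pozzi, \emph{Flach classes and generalised Hecke eigenvalues}, in Elliptic curves and modular forms in arithmetic geometry, Springer Proc. Math. Stat. 527.

\bibitem[DN18]{DN} F.~D\'eglise, W.~Nizio\l, \emph{On \(p\)-adic absolute Hodge cohomology and syntomic coefficients I}, Comment. Math. Helv. 93 (2018).

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

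\bibitem[Fla92]{Flach} M.~Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).

\bibitem[FPR94]{FPR} J.-M.~Fontaine, B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994.

\bibitem[GPS14]{GPS} M.~Groth, K.~Ponto, M.~Shulman, \emph{The additivity of traces in monoidal derivators}, J. K-Theory 14 (2014).

\bibitem[GHW]{GHW} D.~Gulotta, D.~Hansen, J.~Weinstein, \emph{An enhanced six-functor formalism for diamonds and v-stacks}, arXiv:2202.12467.

\bibitem[Ham]{Hamann} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.

\bibitem[HHS]{HHS} L.~Hamann, D.~Hansen, P.~Scholze, \emph{Geometric Eisenstein series I: Finiteness theorems}, arXiv:2409.07363.

\bibitem[KM16]{KimMP} W.~Kim, K.~Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016).

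\bibitem[Kis10]{Kisin} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Lan12]{Lan} K.-W.~Lan, \emph{Toroidal compactifications of PEL-type Kuga families}, Algebra Number Theory 6 (2012).

\bibitem[LS18]{LanStroh} K.-W.~Lan, B.~Stroh, \emph{Nearby cycles of automorphic \'etale sheaves, II}, in Cohomology of arithmetic groups, Springer Proc. Math. Stat. 245, 2018.

\bibitem[LS04]{LiSchwermer} J.-S.~Li, J.~Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[LZ]{LZ} D.~Loeffler, S.~Zerbes, \emph{An Euler system for the adjoint of a modular form}, arXiv:2312.04665.

\bibitem[Mad19]{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[May01]{May} J.~P.~May, \emph{The additivity of traces in triangulated categories}, Adv. Math. 163 (2001).

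\bibitem[Mil92]{Mildenhall} S.~Mildenhall, \emph{Cycles in a product of elliptic curves, and a group analogous to the class group}, Duke Math. J. 67 (1992).

\bibitem[Nek18]{Nekovar} J.~Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[NT23]{NT} J.~Newton, J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Sch15]{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[vdH]{vdH} T.~van den Hove, \emph{The stack of spherical Langlands parameters}, with an appendix by S.~Cotner, arXiv preprint, 2024.

\bibitem[Wan1]{Wang1} H.~Wang, \emph{Flach system on quaternionic Hilbert--Blumenthal surfaces and distinguished periods}, arXiv:2303.16703.

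\bibitem[Wan2]{Wang2} H.~Wang, \emph{Flach system of Jacquet--Langlands type and quaternionic period}, arXiv:2304.03077.

\bibitem[Wes00]{WestonThesis} T.~Weston, \emph{On Selmer groups of geometric Galois representations}, Ph.D. thesis, Harvard University, 2000.

\bibitem[Wes02]{Weston} T.~Weston, \emph{Algebraic cycles, modular forms and Euler systems}, J. Reine Angew. Math. 543 (2002).

\bibitem[Vig16]{Vigneras} M.-F.~Vign\'eras, \emph{The pro-\(p\)-Iwahori Hecke algebra of a reductive \(p\)-adic group I}, Compos. Math. 152 (2016).

\bibitem[Wu]{Wu} Z.~Wu, \emph{\(S=T\) for Shimura varieties and \(p\)-adic shtukas}, arXiv preprint, 2021.

\end{thebibliography}

\end{document}
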